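# Anderson Accelerated Mirror Prox and the Oracle Complexity of Semidefinite and $\ell_p$ Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimization of a maximum of $m$ affine functions over a convex subset of the Schatten $p$-ball, when the data can be reached only through products with the constraint operator and its adjoint. The problem includes semidefinite feasibility, eigenvalue minimization, margin maximization, and $\ell_\infty$ regression. We give an Anderson accelerated mirror prox (A2MP) method that reaches accuracy $\epsilon$ with $\tilde O(\epsilon^{-2/3})$ products when $1\le p\le 2$, and with $\tilde O(\epsilon^{-p/(p+1)})$ products when $2\le p\le\infty$. For semidefinite feasibility this improves the $\tilde O(1/\epsilon)$ bound of mirror prox and smoothing. We also prove a matching lower bound for $p>2$. With a known lower bound for $p\le2$, this determines the deterministic oracle complexity for every $p$, up to logarithmic factors. Matching bounds were previously known only for vectors with $p=1$ or $p=2$.

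## 1. Introduction

### 1.1. Problem setting

We are interested in the problem

$$
\begin{array}{ll}\text{minimize}&\max_{i=1,\dots,m}\ \big(\langle A_i,X\rangle-b_i\big)\\ \text{subject to}&X\in\mathcal X,\end{array}\tag{1.1}
$$

where $X$ and the $A_i$ are symmetric $n\times n$ matrices and $\langle A,X\rangle=\operatorname{tr}(AX)$. Let $\|\cdot\|_p$ denote the Schatten $p$-norm, which is the $\ell_p$ norm of the eigenvalues. Fix $p\in[1,\infty]$ and let $1/p+1/q=1$. We assume that $\mathcal X$ is nonempty, compact, and convex, and that

$$
\|X\|_p\le1\quad(X\in\mathcal X),\qquad \|A_i\|_q\le1\quad(i=1,\dots,m).
$$

**Special cases.** For $p=1$ we may take the *spectraplex* $\mathcal X=\{X\succeq0:\operatorname{tr}X=1\}$, which gives semidefinite programming with a trace normalization. When all matrices are diagonal, (1.1) is a matrix game between an $\ell_p$ ball and a simplex.

**Saddle form.** Write $\mathcal AX=(\langle A_i,X\rangle)_{i=1}^m$ and $\mathcal A^*y=\sum_iy_iA_i$. Let $\Delta$ be the probability simplex in $\mathbf R^m$, and set $\mathcal Z=\mathcal X\times\Delta$. Problem (1.1) is the minimax problem for $f(X,y)=y^T(\mathcal AX-b)$ on $\mathcal Z$. We measure accuracy by

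$$
\operatorname{gap}(X,y)=\max_{y'\in\Delta}f(X,y')-\min_{X'\in\mathcal X}f(X',y),
$$

which bounds the suboptimality of $X$ in (1.1).

**Oracle.** The set $\mathcal X$, the vector $b$, and the exponent $p$ are known, but the $A_i$ are not. An oracle call at $(X,y)$ returns $\mathcal AX$ and $\mathcal A^*y$. We count these calls and do not charge for other computation. The symbols $\tilde O$ and $\tilde\Omega$ hide factors that are polylogarithmic in $m$, $n$, and $1/\epsilon$.

### 1.2. Related work

Mirror prox [16] solves (1.1) with $\tilde O(1/\epsilon)$ calls when $p\le2$, and smoothing [17] gives the same order for eigenvalue problems. To our knowledge, this is still the best bound for the spectraplex and for $1<p<2$. For vectors with $p=\infty$, Sherman [18] obtained $\tilde O(1/\epsilon)$ iterations. His method also multiplies by the entrywise absolute value of the data matrix, which our oracle does not provide.

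Karmarkar, O'Carroll, and Sidford [9, 10] were the first to go below $1/\epsilon$. They reached $\tilde O(\epsilon^{-2/3})$ when $\mathcal X$ is a simplex or a Euclidean ball. Kornowski and Shamir [11] proved a deterministic lower bound of $\tilde\Omega(\epsilon^{-2/3})$ for every $\ell_p$ ball; see [20] for randomized methods. These results meet for $p=1$ and $p=2$. They leave open the other values of $p$ and the semidefinite case.

Anderson acceleration (AA) [1] fits an affine model to past evaluations of a map and moves to the fixed point of the model. It can be viewed as a multisecant quasi-Newton method [6], and it is unstable unless modified [7, 21]. One remedy is that of Fu, Zhang, and Boyd [7]. They regularize the fit with a weight computed from squared differences of past iterates, which keeps the extrapolation bounded. They then accept candidates under a safeguard whose tolerances are summable. Their purpose was global convergence of accelerated Douglas–Rachford splitting. Our method resembles this design, but aims to improve a worst-case rate.

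Several other ingredients also have precedents.

- From [9, 10] we take the principle that each oracle call should either advance the iteration or reduce a locally weighted error in a model of $\mathcal A$. Jiang and Mokhtari [8] use a similar principle for quasi-Newton methods, with dimension-dependent rates.
- Our averaged centers are a variant of the prox multi-point method of [10], written as a mean value iteration [12].
- The safeguard is a hybrid proximal extragradient test [19]. The proximal parameter is chosen by a search, as in [5, 9, 14].
- Our lower bound adapts the chain construction of [11], which goes back to [15].

### 1.3. Contribution

Put $\bar p=\max(p,2)$. We show that the deterministic oracle complexity of (1.1) is $\epsilon^{-\bar p/(\bar p+1)}$, up to logarithmic factors. The table omits those factors.

| Set $\mathcal X$ | Earlier upper bound | Earlier lower bound | This paper (both bounds) |
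|---|---|---|---|
| simplex, $\ell_2$ ball | $\epsilon^{-2/3}$ [10] | $\epsilon^{-2/3}$ [11] | $\epsilon^{-2/3}$ |
| spectraplex | $\epsilon^{-1}$ [16, 17] | $\epsilon^{-2/3}$ [11] | $\epsilon^{-2/3}$ |
| $\ell_p$ or Schatten ball, $1<p<2$ | $\epsilon^{-1}$ [16] | $\epsilon^{-2/3}$ [11] | $\epsilon^{-2/3}$ |
| $\ell_p$ or Schatten ball, $2<p<\infty$ | none below $\epsilon^{-1}$ known to us | $\epsilon^{-2/3}$ [11] | $\epsilon^{-p/(p+1)}$ |
| $\ell_\infty$ ball | $\epsilon^{-1}$, stronger oracle [18] | $\epsilon^{-2/3}$ [11] | $\epsilon^{-1}$ |

The upper bound holds for every compact convex subset of the Schatten ball, including $p=\infty$.

The analysis in [9, 10] relies on subproblems in which each simplex coordinate changes by at most a constant factor. That property is not available for matrix iterates or for general constraint sets. We replace it with one increasing regularization weight that dominates all the proximal centers and has polylogarithmic trace. A norm bound and a norm penalty on the model control the part of each step that this weight does not cover.

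**Outline.** Section 2 reviews mirror prox, and section 3 describes A2MP. Section 4 states the upper and lower bounds. Section 5 gives examples, and section 6 concludes. The longer proofs are in the supplementary materials.

## 2. Mirror prox

**Normalization.** Let $L=\log(8n)$, so that $n^{1/(L+1)}\le3$. If $q>L+1$, we replace $q$ by $L+1$ and divide $\mathcal A$ and $b$ by $3$. If $p>L+1$, we replace $p$ by $L+1$ and divide $\mathcal X$ and $b$ by $3$. In both cases the other exponent becomes the new conjugate.

The assumptions of section 1.1 are preserved, the gap is divided by $3$, and $\bar p$ does not increase. So in the description and analysis of the algorithm we assume

$$
1<p<\infty,\qquad r:=\max(p,q)\le L+1 .
$$

**Divergence.** Define

$$
h(X)=\begin{cases}\frac{2}{p-1}\|X\|_p^p,&p<2,\\ \|X\|_p^p,&p\ge2,\end{cases}
$$

and let $D_h(X,X')=h(X)-h(X')-\langle\nabla h(X'),X-X'\rangle$. For $u=(X,y)$ and $u'=(X',y')$, put

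$$
D(u,u')=D_h(X,X')+\textstyle\sum_iy_i\log(y_i/y_i').
$$

The reference point $z^0=(0,\mathbf 1/m)$ need not lie in $\mathcal Z$. It satisfies

$$
D(u,z^0)\le\Gamma:=2r+\log m\qquad(u\in\mathcal Z).\tag{2.1}
$$

**Proximal step.** Take a center $c\in\mathcal Z$ with positive $y$-part and a parameter $\mu>0$. Define

$$
P_c^\mu(g)=\operatorname*{argmin}_{z\in\mathcal Z}\ \big(\langle g,z\rangle+\mu D(z,c)\big).
$$

The point $z=P^\mu_c(g)$ again has positive $y$-part, and its optimality condition reads

$$
\langle g,z-u\rangle\le\mu\big(D(u,c)-D(u,z)-D(z,c)\big)\qquad(u\in\mathcal Z).\tag{2.2}
$$

**Fixed-point form.** One oracle call evaluates $F(X,y)=(\mathcal A^*y,\ b-\mathcal AX)$. For $x=(X,y)$ and $u=(X',y')$ we have

$$
\langle F(x),x-u\rangle=f(X,y')-f(X',y).\tag{2.3}
$$

The proximal point method moves from $c$ to the fixed point of $x\mapsto P^\mu_c(F(x))$. After $T$ steps its average iterate has gap at most $\mu\Gamma/T$, when it is started at a minimizer of $D(\cdot,z^0)$ over $\mathcal Z$. Mirror prox approximates the fixed point by applying the map twice, which is accurate enough only if $\mu$ is bounded away from zero. We will use AA to approximate the fixed point when $\mu$ is small.

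## 3. Anderson accelerated mirror prox

### 3.1. Anderson acceleration

The only unknown part of the fixed-point map is $\mathcal A$, so this is the part we model. A *model* is a tuple $\mathcal B=(B_1,\dots,B_m)$ of symmetric matrices. We write $F_{\mathcal B}$ for the map $F$ with $\mathcal B$ in place of $\mathcal A$.

Let $\mathcal C$ be the set of models that satisfy $\|B_i\|_q\le1$ for all $i$ and obey the secant equations

$$
\mathcal BX=\mathcal AX,\qquad\mathcal B^*y=\mathcal A^*y\qquad\text{for every }(X,y)\text{ queried so far.}
$$

This set is compact and convex, contains $\mathcal A$, and shrinks with each call.

Given $\mathcal B\in\mathcal C$, the *AA candidate* $x(\mu)$ is the solution of

$$
x=P_c^\mu(F_{\mathcal B}(x)).\tag{3.1}
$$

Equivalently, with $c=(X_c,y_c)$, it is the unique saddle point on $\mathcal Z$ of

$$
y^T(\mathcal BX-b)+\mu D_h(X,X_c)-\mu\textstyle\sum_iy_i\log(y_i/y_{c,i}).
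$$

Computing it takes no oracle calls.

### 3.2. Main algorithm

Fix the number of steps $T\ge1$, and set

$$
J=\lceil\log_2(T+2)\rceil,\qquad\delta^2=\frac{4\Gamma J}{T},\qquad\Lambda=73\,\Gamma J^2,\qquad\lambda=400\sqrt\Lambda\,\delta^{2/\bar p}.\tag{3.2}
$$

**Averaged centers.** Step $k$ starts from a center $c^k=(X_c^k,y_c^k)$ and produces a point $z^k$. We set $c^l=z^l=z^0$ for all integers $l\le0$. With $\omega_t=1/(t(t+1))$, the center is

$$
c^k=\operatorname*{argmin}_{z\in\mathcal Z}\ \sum_{l<k}\omega_{k-l}\,D(z,z^l).\tag{3.3}
$$

The weights sum to one, and the indices $l\le0$ together carry weight $1/k$.

**Adaptive regularization.** For $p<2$, let $M(X)$ be the matrix obtained by applying $t\mapsto\operatorname{sign}(t)|t|^{p/2}$ to the eigenvalues of $X$, and let $\alpha=2/p-1\in(0,1)$. For $p\ge2$, let $M(X)=0$. From the squared differences of past centers we form

$$
\begin{aligned}
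w^k&=\frac2m\mathbf 1+9J\sum_{l<l'\le k}\omega_{l'-l}\Big(\sqrt{y_c^{l'}}-\sqrt{y_c^{l}}\Big)^2,\\
Z_k&=9J\sum_{l<l'\le k}\omega_{l'-l}\big(M(X_c^{l'})-M(X_c^l)\big)^2 .
\end{aligned}\tag{3.4}
$$

The operations in the first line are entrywise. The square in the second line is a matrix square. The model is the minimizer over $\mathcal C$ of

$$
\Psi_k(\mathcal B)=\sum_{i=1}^mw_i^kR_k(B_i),\qquad
R_k(B)=\begin{cases}\operatorname{tr}(Z_k^\alpha B^2)+\|B\|_q^q,&p<2,\\ \|B\|_q^2,&p\ge2.\end{cases}\tag{3.5}
$$

**Choice of $\mu$.** If $D(x(\lambda),c)\le\delta^2$, we take $\mu=\lambda$. Otherwise we take any $\mu>\lambda$ with $D(x(\mu),c)=\delta^2$.

Such a value exists by the intermediate value theorem. Indeed, $x(\mu)$ is continuous in $\mu$, by uniqueness of the saddle point and compactness. Moreover, (2.2) with $u=c$ shows that $D(x(\mu),c)=O(1/\mu)$.

**Safeguard.** We call the oracle at the candidate $x$ and apply the true map, $z=P^\mu_c(F(x))$. The candidate is accepted if

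$$
\langle F(x)-F_{\mathcal B}(x),\,x-z\rangle\le\tfrac\lambda4\big(\delta^2+D(z,x)\big).\tag{3.6}
$$

Where [7] falls back on the unaccelerated step, we refit the model with the new secant equations and try again.

---

**Algorithm 3.1.** Anderson Accelerated Mirror Prox (A2MP)

1. **Input:** number of steps $T$. Set the parameters (3.2).
2. **For** $k=1,\dots,T$:
3. &emsp; Compute $c=c^k$ from (3.3), and call the oracle at $c$.
4. &emsp; Update the weights (3.4).
5. &emsp; **Repeat**
6. &emsp;&emsp; Fit the model $\mathcal B=\operatorname{argmin}_{\mathcal C}\Psi_k$.
7. &emsp;&emsp; Choose $\mu$, and compute the candidate $x$ from (3.1).
8. &emsp;&emsp; Call the oracle at $x$, and set $z=P_c^\mu(F(x))$.
9. &emsp; **until** (3.6) holds.
10. &emsp; Set $x^k=x$, $z^k=z$, and $\mu_k=\mu$.
11. **Output** $\bar x=\sum_k\mu_k^{-1}x^k\big/\sum_k\mu_k^{-1}$.

---

## 4. Global convergence

### 4.1. Effect of the regularization

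The weights (3.4) increase with $k$. Our first lemma shows that they dominate the current center. Its proof is a dyadic chaining argument of Rademacher–Menshov type.

**Lemma 4.1.** *For $1\le k\le T$, we have $y_c^k\le w^k$ entrywise and $M(X_c^k)^2\preceq Z_k$.*

*Proof.* Let $(\xi_l)_{l\le k}$ be vectors with $\xi_l=\xi_0$ for $l\le0$. For $j=0,\dots,J$, let $\bar\xi_j$ be the average of $\xi_l$ over

$$
I_j=\{l:\ 2^j\le k-l+1<2^{j+1}\}.
$$

Then $\bar\xi_0=\xi_k$. Also $\bar\xi_J=\xi_0$, because $2^J>k$.

There are $2\cdot4^j$ pairs $(l',l)\in I_j\times I_{j+1}$. Each has $l'-l\le3\cdot2^j-1$, and hence $\omega_{l'-l}\ge1/(9\cdot4^j)$. Jensen's inequality gives

$$
\|\bar\xi_j-\bar\xi_{j+1}\|_2^2\le\tfrac92\sum_{l'\in I_j,\ l\in I_{j+1}}\omega_{l'-l}\|\xi_{l'}-\xi_l\|_2^2 .
$$

Summing the $J$ differences and using the Cauchy–Schwarz inequality, we obtain

$$
\|\xi_k\|_2^2\le2\|\xi_0\|_2^2+9J\sum_{l<l'\le k}\omega_{l'-l}\|\xi_{l'}-\xi_l\|_2^2 .
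$$

The first claim follows by taking $\xi_l=(y^l_{c,i})^{1/2}$. The second follows by taking $\xi_l=M(X_c^l)v$ for an arbitrary $v\in\mathbf R^n$. ∎

We show in the supplementary materials that $\mathbf 1^Tw^k+\operatorname{tr}Z_k\le\Lambda$ throughout the run. The optimal value of the fitting problem in line 6 is therefore polylogarithmic. This value never decreases, and each rejected candidate raises it by more than $2\delta^2/r$. This is what limits the number of rejections.

### 4.2. Convergence results

**Theorem 4.2.** *For every $T\ge1$, A2MP terminates after at most $700\,\Gamma^2J^3\,T$ oracle calls, and its output satisfies*

$$
\operatorname{gap}(\bar x)\le400\sqrt{73\,\Gamma}\;J\left(\frac{4\Gamma J}{T}\right)^{1+1/\bar p}.
$$

*Consequently, for every $p\in[1,\infty]$ and $\epsilon\in(0,1)$, a point with gap at most $\epsilon$ can be found deterministically with $\tilde O(\epsilon^{-\bar p/(\bar p+1)})$ calls. The hidden factors do not depend on $p$, $b$, or $\mathcal X$.*

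The proof is in part B of the supplementary materials.

### 4.3. Lower bounds

Consider the vector problem

$$
\begin{array}{ll}\text{minimize}&\max_i\,(Ax)_i\\ \text{subject to}&\|x\|_p\le1,\end{array}\tag{4.1}
$$

where the rows of $A\in\mathbf R^{m\times n}$ lie in the unit $\ell_q$ ball. An oracle call returns $Ax$ and $A^Ty$ for arbitrary $x$ and $y$.

**Theorem 4.3.** *Let $p\in[1,\infty]$ and $k\ge1$, and set $n=(k+1)(k+2)$ and $m=2k(k+2)$. For every deterministic method that makes at most $k$ calls, there is an instance of (4.1) on which its output is suboptimal by at least $\frac13(k+1)^{-1-1/p}$.*

The proof is in part C. For $p>2$, this improves the exponent in [11].

For $p\le2$ we use the main theorem of [11], which states the following. There is a constant $C$ such that, if $k>C$, $n>Ck$, and $m>Ck^2\log k$, then every deterministic method with $k$ calls is suboptimal on some instance of (4.1) by at least

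$$
\Big(Ck\big(\sqrt{k\log(mn)}+\log(mn)\big)\Big)^{-1}.
$$

**Corollary 4.4.** *Let $p\in[1,\infty]$, and let $\mathcal X$ be the unit $\ell_p$ ball, the unit Schatten $p$-ball, or (for $p=1$) the spectraplex. For suitable $m$ and $n$ polynomial in $1/\epsilon$, every deterministic method needs $\tilde\Omega(\epsilon^{-\bar p/(\bar p+1)})$ calls to solve (1.1) to accuracy $\epsilon$. So Theorem 4.2 is optimal up to logarithmic factors.*

*Proof.* The vector case follows from the two lower bounds above.

For the Schatten ball, let $A_i$ be the diagonal matrix formed from the $i$th row $a_i$ of $A$. The objective and the oracle then depend on $X$ only through its diagonal. The diagonal ranges over the unit $\ell_p$ ball, so any method for the matrix problem solves (4.1) with the same number of calls.

For the spectraplex, take $A_i=\operatorname{diag}(a_i,-a_i)$. The same argument applies, since $X\mapsto(X_{jj}-X_{n+j,n+j})_{j=1}^n$ maps the spectraplex of order $2n$ onto the unit $\ell_1$ ball. ∎

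## 5. Examples

### 5.1. Semidefinite feasibility

Suppose the $A_i$ have operator norm at most one, and we seek $X$ with

$$
X\succeq0,\qquad\operatorname{tr}X=1,\qquad\langle A_i,X\rangle\le b_i,\quad i=1,\dots,m.
$$

With $\tilde O(\epsilon^{-2/3})$ calls, A2MP returns a pair $(\bar X,\bar y)$ with gap at most $\epsilon$. Either $\bar X$ violates no constraint by more than $\epsilon$, or

$$
\lambda_{\min}(\mathcal A^*\bar y)>b^T\bar y .
$$

In the second case, $\bar y$ certifies that the system is infeasible.

### 5.2. Eigenvalue minimization

Apply A2MP on the spectraplex with data $-A_i$ and $b=0$. Then $\bar y$ minimizes $\lambda_{\max}(\sum_iy_iA_i)$ over $\Delta$ to within $\epsilon$, again with $\tilde O(\epsilon^{-2/3})$ calls.

### 5.3. Regression in the maximum norm

Minimizing $\|Ax-b\|_\infty$ over a closed convex subset of the $\ell_p$ ball has the form (1.1), after each row is listed with both signs. For a box, A2MP needs $\tilde O(1/\epsilon)$ products with $A$ and $A^T$ and no other access to $A$. By Theorem 4.3, this order cannot be improved for box-constrained games in general.

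## 6. Conclusions

We have determined, up to logarithmic factors, how many operator products a deterministic method needs to solve a game between a simplex and an $\ell_p$ ball, a Schatten ball, or a spectraplex. The optimal method combines a regularized multisecant model with a safeguard.

Our results concern oracle calls only. The auxiliary problems are explicit convex programs, which we assume are solved exactly, and we claim no improvement in running time or memory. Finding a cheap implementation of the model fit is a natural next step. So is extending Theorem 4.3 to randomized methods.

## Supplementary Materials

### A. Preliminaries

We use the following published inequalities for symmetric matrices $U$ and $V$.

- **(F1)** [13] For $s\ge2$,
$$\|U\|_s^s+\|V\|_s^s-2\big\|\tfrac{U+V}2\big\|_s^s\ge2\big\|\tfrac{U-V}2\big\|_s^s.$$
- **(F2)** [3] For $1<s\le2$,
$$\|U\|_s^2+\|V\|_s^2-2\big\|\tfrac{U+V}2\big\|_s^2\ge2(s-1)\big\|\tfrac{U-V}2\big\|_s^2.$$
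- **(F3)** (Löwner–Heinz; see [4]) If $0\preceq U\preceq V$ and $0<\alpha<1$, then $U^\alpha\preceq V^\alpha$.
- **(F4)** [2] If $U,V\succeq0$ and $0<\alpha<1$, then $\|(U+V)^\alpha-U^\alpha\|_{1/\alpha}\le(\operatorname{tr}V)^\alpha$.

For $p<2$ we have $\alpha+2/q=1$, so Hölder's inequality gives

$$
\operatorname{tr}(UG^2)\le\|U\|_{1/\alpha}\|G\|_q^2\tag{A.1}
$$

for symmetric $U$ and $G$. We write $|X|=(X^2)^{1/2}$ and $\|\cdot\|_F=\|\cdot\|_2$.

**Lemma A.1.** *Let $X$, $X'$, and $G$ be symmetric.*

*(i) If $p\ge2$, then $\|X-X'\|_p\le2D_h(X,X')^{1/p}$.*

*(ii) If $p<2$, then $\|M(X)-M(X')\|_F^2\le D_h(X,X')$.*

*(iii) If $p<2$, then*

$$
\langle G,X-X'\rangle^2\le4\,\|M(X)-M(X')\|_F^2\,\Big(\operatorname{tr}(|X|^{2-p}G^2)+\operatorname{tr}(|X'|^{2-p}G^2)\Big).
$$

*Proof.* (i) Convexity gives $D_h(X,X')\ge h(X)+h(X')-2h(\frac{X+X'}2)$. Now apply (F1).

For (ii) and (iii), let $(t_j,e_j)$ and $(t'_l,e'_l)$ be orthonormal eigensystems of $X$ and $X'$. Put $\pi_{jl}=e_j^Te_l'$. Then

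$$
e_j^T(X-X')e_l'=(t_j-t_l')\pi_{jl},\qquad e_j^T\big(M(X)-M(X')\big)e_l'=\big(M(t_j)-M(t_l')\big)\pi_{jl}.\tag{A.2}
$$

(ii) Expanding the traces shows that $D_h(X,X')=\sum_{j,l}\pi_{jl}^2D_h(t_j,t_l')$. By (A.2), it suffices to treat scalars $t$ and $t'$.

Let $a=|t|^{p/2}$ and $a'=|t'|^{p/2}$. Then

$$
\tfrac{p-1}2D_h(t,t')=a^2+(p-1)a'^2-p\,t\operatorname{sign}(t')|t'|^{p-1}.
$$

Suppose $tt'\ge0$. The weighted arithmetic–geometric mean inequality gives

$$
p|t||t'|^{p-1}=p\,(a^2)^\alpha(aa')^{1-\alpha}\le(2-p)a^2+2(p-1)aa'.
$$

Hence $D_h(t,t')\ge2(a-a')^2$. If instead $tt'<0$, then $D_h(t,t')\ge2(a^2+a'^2)\ge(a+a')^2$. In both cases $D_h(t,t')\ge(M(t)-M(t'))^2$.

(iii) The inverse of the scalar map $M$ has derivative $\frac2p|t|^{1-p/2}$ at $M(t)$. Therefore

$$
|t-t'|\le2\,|M(t)-M(t')|\,\big(|t|^{2-p}+|t'|^{2-p}\big)^{1/2}.
$$

Insert this in $\langle G,X-X'\rangle=\sum_{j,l}(e_j^TGe_l')(t_j-t_l')\pi_{jl}$. The Cauchy–Schwarz inequality and (A.2) give the claim. ∎

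Define a pseudometric by

$$
d(u,u')^2=\|M(X)-M(X')\|_F^2+\|\sqrt y-\sqrt{y'}\|_2^2 .
$$

Relative entropy dominates $\|\sqrt y-\sqrt{y'}\|_2^2$. Together with Lemma A.1(ii), this gives

$$
d(u,u')^2\le D(u,u').\tag{A.3}
$$

### B. Proof of Theorem 4.2

We first sum the accepted steps. We then bound the weights and show that a rejection forces a change in the model.

**Lemma B.1.** *Let $1\le K\le T+1$, and suppose that steps $1,\dots,K-1$ have been completed. Define $c^K$ by (3.3), and put*

$$
E_K=\sum_{k=1}^K\sum_{l<k}\omega_{k-l}D(c^k,z^l)+\sum_{k=1}^{K-1}\Big(D(x^k,c^k)+\tfrac34D(z^k,x^k)\Big).
$$

*Then, for all $u\in\mathcal Z$,*

$$
\sum_{k=1}^{K-1}\mu_k^{-1}\langle F(x^k),x^k-u\rangle+E_K\le2\Gamma J.\tag{B.1}
$$

*In particular, $E_K\le2\Gamma J$.*

*Proof.* Consider an accepted step, and omit the index $k$. Apply (2.2) to $z$, and apply it to $x$ with comparison point $z$:

$$
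\begin{aligned}
\langle F(x),z-u\rangle&\le\mu\big(D(u,c)-D(u,z)-D(z,c)\big),\\
\langle F_{\mathcal B}(x),x-z\rangle&\le\mu\big(D(z,c)-D(z,x)-D(x,c)\big).
\end{aligned}
$$

Adding these two inequalities to (3.6) and using $\lambda\le\mu$, we get

$$
\mu^{-1}\langle F(x),x-u\rangle+D(x,c)+\tfrac34D(z,x)\le D(u,c)-D(u,z)+\tfrac14\delta^2.\tag{B.2}
$$

The objective in (3.3) differs from $D(\cdot,z^0)$ by an affine function. Its optimality condition therefore gives

$$
D(u,c^k)+\sum_{l<k}\omega_{k-l}D(c^k,z^l)\le\sum_{l<k}\omega_{k-l}D(u,z^l).\tag{B.3}
$$

Sum (B.2) over $1\le k<K$ and (B.3) over $1\le k\le K$, and discard $D(u,c^K)\ge0$.

On the right-hand side, each $D(u,z^l)$ with $1\le l<K$ has coefficient $\sum_{k=l+1}^K\omega_{k-l}-1\le0$. The term $D(u,z^0)$ has coefficient $\sum_{k=1}^K1/k\le\log_2(K+1)\le J$. By (2.1) and (3.2), the right-hand side is at most $\Gamma J+T\delta^2/4=2\Gamma J$. This proves (B.1).

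If $u$ is a saddle point of $f$, then the first sum in (B.1) is nonnegative by (2.3). Hence $E_K\le2\Gamma J$. ∎

**Lemma B.2.** *During step $k$, we have $\mathbf 1^Tw^k+\operatorname{tr}Z_k\le\Lambda$ and $\Psi_k(\mathcal A)\le2\Lambda^2$.*

*Proof.* By (3.4),

$$
\mathbf 1^Tw^k+\operatorname{tr}Z_k=2+9J\sum_{l<l'\le k}\omega_{l'-l}\,d(c^{l'},c^l)^2 .
$$

Terms with $l'\le0$ vanish. For $l\le0<l'$, (A.3) gives $d(c^{l'},c^l)^2\le D(c^{l'},z^l)$. For $l\ge1$, the triangle inequality and (A.3) give

$$
d(c^{l'},c^l)^2\le3\big(D(c^{l'},z^l)+D(z^l,x^l)+D(x^l,c^l)\big).
$$

Since $\sum_{l'>l}\omega_{l'-l}\le1$, the double sum is at most $4E_k\le8\Gamma J$. The total is thus at most $2+72\,\Gamma J^2\le\Lambda$.

For $p\ge2$ we have $R_k(A_i)\le1$. For $p<2$, (A.1) gives $R_k(A_i)\le(\operatorname{tr}Z_k)^\alpha+1\le2\Lambda$. The bound on $\Psi_k(\mathcal A)$ follows. ∎

Now consider one pass through lines 6–8 in step $k$, with model $\mathcal B$ and candidate $x$. Let $\mathcal B'$ be the minimizer of $\Psi_k$ over $\mathcal C$ after the call at $x$. Put $\mathcal G=(\mathcal B'-\mathcal B)/2$, so that $\|G_i\|_q\le1$ for all $i$.

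**Lemma B.3.** *If $\Psi_k(\mathcal G)\le\delta^2$, then the candidate is accepted.*

*Proof.* Write $c=(X_c,y_c)$, $x=(X,y)$, and $z=(X_+,y_+)$. Put

$$
\sigma^2=\delta^2+D(z,x),\qquad\beta=2/\bar p\in(0,1],\qquad\|v\|_w^2=\textstyle\sum_iw_i^kv_i^2 .
$$

Both models agree with $\mathcal A$ at $c$, and $\mathcal B'$ also agrees with it at $x$. So the left-hand side of (3.6) equals

$$
2(y-y_c)^T\mathcal G(X-X_+)-2(y-y_+)^T\mathcal G(X-X_c).\tag{B.4}
$$

In the next two steps, $(X',y',s)$ stands for either $(X_c,y_c,\delta)$ or $(X_+,y_+,\sigma)$. Recall that $D(x,c)\le\delta^2$ and $D(z,x)\le\sigma^2$. By (A.3), in both cases

$$
d(x,c)\le\delta\le s,\qquad d\big(x,(X',y')\big)\le s,\qquad d\big((X',y'),c\big)\le2s.
$$

*Step 1: the simplex factor.* Factor $y-y'=(\sqrt y-\sqrt{y'})(\sqrt y+\sqrt{y'})$ entrywise. We have

$$
\sqrt y+\sqrt{y'}\le2\sqrt{y_c}+|\sqrt y-\sqrt{y_c}|+|\sqrt{y'}-\sqrt{y_c}|,
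$$

and $y_c\le w^k$ by Lemma 4.1. The Cauchy–Schwarz inequality gives

$$
|(y-y')^Tv|\le s\big(2\|v\|_w+3s\|v\|_\infty\big)\qquad(v\in\mathbf R^m).\tag{B.5}
$$

*Step 2: the matrix factor.* We claim that $v=\mathcal G(X-X')$ satisfies

$$
\|v\|_\infty\le3s^\beta,\qquad\|v\|_w\le9\sqrt\Lambda\,s^{1+\beta}.\tag{B.6}
$$

If $p\ge2$, Lemma A.1(i) gives $|v_i|\le2s^\beta\|G_i\|_q$. Hence $\|v\|_\infty\le2s^\beta$ and $\|v\|_w\le2s^\beta\,\Psi_k(\mathcal G)^{1/2}\le2s^{1+\beta}$.

Now let $p<2$, so that $\beta=1$, and let $Y$ be $X$ or $X'$. By (A.1),

$$
\operatorname{tr}(|Y|^{2-p}G_i^2)\le\|Y\|_p^{2-p}\|G_i\|_q^2\le1.
$$

Lemma A.1(iii) then gives $v_i^2\le8s^2$, which proves the first bound in (B.6).

For the second bound, put $H=M(Y)-M(X_c)$, so that $\operatorname{tr}H^2\le4s^2$. By Lemma 4.1,

$$
M(Y)^2\preceq2M(X_c)^2+2H^2\preceq2(Z_k+H^2).
$$

Since $|Y|^{2-p}=(M(Y)^2)^\alpha$, (F3) gives $|Y|^{2-p}\preceq2(Z_k+H^2)^\alpha$. By (F4) and (A.1),

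$$
\operatorname{tr}(|Y|^{2-p}G_i^2)\le2\Big(\operatorname{tr}(Z_k^\alpha G_i^2)+(4s^2)^\alpha\|G_i\|_q^2\Big)\le2\big(R_k(G_i)+4s^2\big).
$$

The last step uses $(4s^2)^\alpha(\|G_i\|_q^q)^{1-\alpha}\le4s^2+\|G_i\|_q^q$, where $1-\alpha=2/q$.

Lemma A.1(iii) now gives $v_i^2\le16s^2(R_k(G_i)+4s^2)$. Multiply by $w_i^k$, sum over $i$, and use Lemma B.2:

$$
\|v\|_w^2\le16s^2(\delta^2+4\Lambda s^2)\le80\Lambda s^4 .
$$

This proves (B.6).

*Step 3: combining the factors.* By (B.5) and (B.6), the quantity (B.4) is at most

$$
2\delta\big(18\sqrt\Lambda\,\sigma^{1+\beta}+9\delta\sigma^\beta\big)+2\sigma\big(18\sqrt\Lambda\,\delta^{1+\beta}+9\sigma\delta^\beta\big).
$$

Since $\delta\le\sigma$ and $\beta\le1$, each of the four monomials in $\delta$ and $\sigma$ is at most $\delta^\beta\sigma^2$. So (B.4) is at most

$$
(72\sqrt\Lambda+36)\,\delta^\beta\sigma^2\le100\sqrt\Lambda\,\delta^\beta\sigma^2=\tfrac\lambda4\sigma^2 .
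$$

This is (3.6). ∎

We can now prove the theorem.

**Number of calls.** Let $V=\min_{\mathcal C}\Psi_k\ge0$. The weights $w^k$ and $Z_k$ increase with $k$, so $\Psi_k$ increases with $k$ by (F3). The set $\mathcal C$ only shrinks. Hence $V$ never decreases during the run. Since $\mathcal A\in\mathcal C$, Lemma B.2 gives $V\le2\Lambda^2$.

Suppose that a candidate is rejected. The midpoint $(\mathcal B+\mathcal B')/2$ was feasible when $\mathcal B$ was fitted, so

$$
\Psi_k(\mathcal B')-\Psi_k(\mathcal B)\ge\Psi_k(\mathcal B')+\Psi_k(\mathcal B)-2\Psi_k\big(\tfrac{\mathcal B+\mathcal B'}2\big)\ge\tfrac2r\Psi_k(\mathcal G).
$$

For $p<2$, the second inequality follows from (F1) and the parallelogram law. For $p\ge2$, it follows from (F2) and $q-1=1/(p-1)\ge1/r$.

By Lemma B.3, $\Psi_k(\mathcal G)>\delta^2$. So each rejection raises $V$ by more than $2\delta^2/r$. Using $r\le\Gamma/2$, the total number of rejections is at most

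$$
\frac{r\Lambda^2}{\delta^2}\le\frac{73^2}{8}\,\Gamma^2J^3T\le667\,\Gamma^2J^3T.
$$

In particular, the algorithm terminates. The centers and the accepted candidates take $2T$ further calls, which gives the stated count.

**Accuracy.** Apply Lemma B.1 with $K=T+1$. Each step with $\mu_k>\lambda$ contributes $D(x^k,c^k)=\delta^2$ to $E_{T+1}$, and $E_{T+1}\le2\Gamma J=T\delta^2/2$. So at least $T/2$ steps have $\mu_k=\lambda$, and

$$
\textstyle\sum_k\mu_k^{-1}\ge T/(2\lambda).
$$

The function $f$ is affine in each argument. Thus (2.3) and (B.1) give

$$
\operatorname{gap}(\bar x)\le\frac{2\Gamma J}{\sum_k\mu_k^{-1}}\le\frac{4\Gamma J\lambda}{T}=\lambda\delta^2=400\sqrt\Lambda\,\delta^{2+2/\bar p}.
$$

Substituting (3.2) gives the stated bound.

Finally, $\Gamma=O(\log(2mn))$ after normalization. So some $T=\tilde O(\epsilon^{-\bar p/(\bar p+1)})$ makes this bound at most $\epsilon/3$. Undoing the normalization completes the proof. ∎

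### C. Proof of Theorem 4.3

**The instance.** Split the $n$ coordinates into $k+1$ blocks of size $k+2$. For $j=1,\dots,k+1$, we will choose $u_j\in\mathbf R^n$ supported on block $j$, with $\|u_j\|_q=1$. For $j=1,\dots,k$, we will choose $v_j\in\mathbf R^{k+2}$ with $\|v_j\|_\infty=1$.

Index the rows of $A$ by triples $(j,l,\pm)$ with $j\le k$ and $l\le k+2$. Write $\xi_j(x)=u_j^Tx$, and define

$$
3(Ax)_{j,l,\pm}=-\tfrac1k\xi_1(x)\pm v_{j,l}\big(\xi_{j+1}(x)-\xi_j(x)\big).
$$

Every row has $\ell_q$ norm at most one. With $\eta_j(y)=\sum_lv_{j,l}(y_{j,l,+}-y_{j,l,-})$, we have

$$
3A^Ty=-\tfrac1k(\mathbf 1^Ty)\,u_1+\sum_{j=1}^k\eta_j(y)\,(u_{j+1}-u_j).
$$

**The resisting oracle.** We may assume that the method makes exactly $k$ calls. When it makes its $t$th query $(x^t,y^t)$, we choose $u_t$ and $v_t$ so that

$$
\xi_t(x^s)=0,\qquad\eta_t(y^s)=0\qquad(s\le t).
$$

When it returns $x^{k+1}$, we choose $u_{k+1}$ so that $\xi_{k+1}(x^s)=0$ for all $s\le k+1$. Each choice imposes at most $k+1$ homogeneous linear conditions on $k+2$ unknowns, so a normalized solution exists.

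With this rule, $\xi_j(x^t)=\eta_j(y^t)=0$ for all $j\ge t$. Hence $Ax^t$ and $A^Ty^t$ depend only on $u_1,\dots,u_t$ and $v_1,\dots,v_{t-1}$. The answer to each query is thus determined when the query is made, and it agrees with the final matrix.

**The error.** Since $\|v_j\|_\infty=1$,

$$
3\max_i(Ax)_i=-\tfrac1k\xi_1(x)+\max_{j\le k}|\xi_{j+1}(x)-\xi_j(x)| .
$$

At the output, $\xi_{k+1}=0$. So the last maximum is at least $|\xi_1|/k$, and the objective is nonnegative.

On the other hand, block $j$ supports a vector $\hat x_j$ with $\|\hat x_j\|_p=1$ and $u_j^T\hat x_j=1$. The point $x^\star=(k+1)^{-1/p}\sum_j\hat x_j$ is feasible, and $\xi_j(x^\star)=(k+1)^{-1/p}$ for every $j$. Its objective value is $-(k+1)^{-1/p}/(3k)$. The output is therefore suboptimal by at least $\frac13(k+1)^{-1-1/p}$. ∎

## References

[1] D. G. Anderson, Iterative procedures for nonlinear integral equations, *J. ACM*, 12 (1965).

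[2] T. Ando, Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$, *Math. Z.*, 197 (1988).

[3] K. Ball, E. A. Carlen, and E. H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, *Invent. Math.*, 115 (1994).

[4] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[5] Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford, and K. Tian, Acceleration with a ball optimization oracle, *NeurIPS*, 2020.

[6] H. Fang and Y. Saad, Two classes of multisecant methods for nonlinear acceleration, *Numer. Linear Algebra Appl.*, 16 (2009).

[7] A. Fu, J. Zhang, and S. Boyd, Anderson accelerated Douglas–Rachford splitting, *SIAM J. Sci. Comput.*, 42 (2020).

[8] R. Jiang and A. Mokhtari, Online learning guided quasi-Newton methods with global non-asymptotic convergence, arXiv:2410.02626.

[9] I. Karmarkar, L. O'Carroll, and A. Sidford, Solving zero-sum games with fewer matrix-vector products, *FOCS*, 2025.

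[10] I. Karmarkar, L. O'Carroll, and A. Sidford, Solving matrix games with near-optimal matvec complexity, arXiv:2601.02347.

[11] G. Kornowski and O. Shamir, The oracle complexity of simplex-based matrix games, arXiv:2412.06990 (2026 version).

[12] W. R. Mann, Mean value methods in iteration, *Proc. Amer. Math. Soc.*, 4 (1953).

[13] C. A. McCarthy, $c_p$, *Israel J. Math.*, 5 (1967).

[14] R. D. C. Monteiro and B. F. Svaiter, Iteration-complexity of a Newton proximal extragradient method for monotone variational inequalities and inclusion problems, *SIAM J. Optim.*, 22 (2012).

[15] A. Nemirovski, Information-based complexity of linear operator equations, *J. Complexity*, 8 (1992).

[16] A. Nemirovski, Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems, *SIAM J. Optim.*, 15 (2004).

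[17] Yu. Nesterov, Smoothing technique and its applications in semidefinite optimization, *Math. Program.*, 110 (2007).

[18] J. Sherman, Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow, *STOC*, 2017.

[19] M. V. Solodov and B. F. Svaiter, A hybrid approximate extragradient-proximal point algorithm using the enlargement of a maximal monotone operator, *Set-Valued Anal.*, 7 (1999).

[20] W. Wu and C. Fang, Randomized matvec lower bounds for simplex-based matrix games, arXiv:2610.02095.

[21] J. Zhang, B. O'Donoghue, and S. Boyd, Globally convergent type-I Anderson acceleration for nonsmooth fixed-point iterations, *SIAM J. Optim.*, 30 (2020).
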